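\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\CR}{\mathcal R}
\newcommand{\CN}{\mathcal N}
\newcommand{\CM}{\mathcal M}
\newcommand{\CD}{\mathcal D}
\newcommand{\CB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title[Companion laws below the Onsager exponent]{Weak solutions of conservation laws and energy/entropy conservation below the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

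\begin{document}

\begin{abstract}
Weak solutions of a general system of conservation laws satisfy its companion laws when they belong to $B^\alpha_{3,\infty}$ with $\alpha>1/3$. We find the exact threshold for strictly hyperbolic systems in one space dimension that have a coordinate system of Riemann invariants. Locally, this class contains every strictly hyperbolic pair of conservation laws. Membership in $B^\alpha_{p,\infty}$ guarantees the companion laws throughout the class if and only if $\alpha>\max\{1/p,\,3-2\sqrt2\}$. For genuinely nonlinear systems the condition is $\alpha>1/p$, and every H\"older continuous weak solution is locally Lipschitz.

\noindent{\bf Keywords}: entropy conservation, hyperbolic system, Riemann invariants, Onsager's conjecture
\end{abstract}

\maketitle

\section{Introduction}

Onsager's conjecture singles out the H\"older exponent $1/3$ as the borderline for conservation of energy by the incompressible Euler equations. Conservation above this exponent was proved by Constantin, E and Titi \cite{CET}, and failure below it by Isett \cite{Is}. Gwiazda, Mich\'alek and \'Swierczewska-Gwiazda \cite{GMS} showed that the positive half holds for arbitrary systems of conservation laws. We prove that for a basic class of hyperbolic systems the true exponent is much smaller, and we compute it.

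We use the setting of \cite{GMS} with one space variable. Let $\CX\subseteq\R^2$ and $\CO\subseteq\R^n$ be open, write $X=(t,x)$, and consider
\begin{equation}\label{eq:law}
\diver G(U)=\partial_tG_0(U)+\partial_xG_1(U)=0,\qquad U\colon\CX\to\CO .
\end{equation}
A map $Q=(Q_0,Q_1)\colon\CO\to\R^2$ is a \emph{companion} of $G$ if $DQ_j=\CB\,DG_j$, $j=0,1$, for some row vector field $\CB$ of class $C^1$. Lipschitz solutions of \eqref{eq:law} satisfy the \emph{companion law}
\begin{equation}\label{eq:comp}
\diver Q(U)=0 .
\end{equation}
Weak solutions of both equations are understood in the sense of distributions. The question is: \emph{how much regularity forces a weak solution of \eqref{eq:law} to satisfy \eqref{eq:comp}?}

Let us review what is known. By \cite[Theorems 1.1 and 1.2]{GMS}, if $G\in C^2$ and $U$ has compact range, then $U\in B^\alpha_{3,\infty}$ with $\alpha>1/3$ suffices, in any dimension. Bardos, Gwiazda, \'Swierczewska-Gwiazda, Titi and Wiedemann \cite{B1,B2} treated bounded domains and reached a Besov--VMO space of order exactly $1/3$. D\k{e}biec \cite{De} considered fluxes with H\"older continuous derivatives. Shocks lie in $B^{1/p}_{p,\infty}$ for every $p$, so $1/3$ is optimal when $p=3$, but they say nothing about H\"older solutions. In three space dimensions, Mao and Qu \cite{MQ} recently showed that $1/3$ is also the H\"older threshold for the isentropic Euler system.

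In one dimension, continuous solutions of scalar laws conserve all entropies \cite{Da06,ABC}. For systems, Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous periodic solutions of certain genuinely nonlinear pairs. Cheng, Faile and Krupa \cite{CFK} excluded this behaviour in $C^\alpha$ for $\alpha>1/2$ and asked what happens at intermediate regularity. We know of no earlier criterion for \eqref{eq:comp} below the exponent $1/3$ that covers general pairs, or even the $p$-system.

We assume that $G$ is smooth and that the components of $U$ are Riemann invariants of a strictly hyperbolic system. With $\partial_i=\partial/\partial U_i$, this means that
\begin{equation}\label{eq:R}
G_0\text{ is a diffeomorphism onto its image},\qquad
\partial_iG_1=\lambda_i\,\partial_iG_0,\qquad \lambda_1<\dots<\lambda_n .
\end{equation}
Such systems are called \emph{rich} \cite[Chapter 12]{Se}. Every smooth strictly hyperbolic pair takes this form near any state. About the solution we assume that
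\begin{equation}\label{eq:K}
\left.\begin{aligned}
&\text{the essential range $\CR$ of $U$ is compact in $\CO$,}\\
&\text{and, if $n\ge3$, it lies in a closed coordinate box contained in $\CO$.}
\end{aligned}\right\}
\end{equation}
A continuous $U$ satisfies \eqref{eq:K} near every point. Throughout, $0<\alpha<1$, $1<p\le\infty$, and
\[
\alpha_*=3-2\sqrt2=0.1715\ldots
\]

\begin{thm}\label{thm:main}
Assume \eqref{eq:R} and \eqref{eq:K}. Let $U$ be a weak solution of \eqref{eq:law} that belongs locally to $B^\alpha_{p,\infty}$, where
\[
\alpha>\max\{1/p,\ \alpha_*\}.
\]
Then $U$ satisfies every companion law \eqref{eq:comp}.
\end{thm}

The system is \emph{genuinely nonlinear} if each $\partial_i\lambda_i$ is positive throughout $\CO$ or negative throughout $\CO$.

\begin{thm}\label{thm:gnl}
If the system is genuinely nonlinear, then Theorem \ref{thm:main} holds for all $\alpha>1/p$. If moreover $U$ is continuous, then it is locally Lipschitz and
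\[
|D_XU(X)|\le C/\dist(X,\partial\CX)\quad\text{a.e.},\qquad C=C(G,\CR,\alpha,p).
\]
In particular, this applies to solutions that are H\"older continuous with any positive exponent.
\end{thm}

The next theorem shows that $\alpha_*$ cannot be lowered, even to the endpoint. It also shows that \cite[Theorem 1.2]{GMS} admits no such improvement for all strictly hyperbolic systems in one dimension.

\begin{thm}\label{thm:sharp}
{\rm(i)} The system
\begin{equation}\label{eq:model}
\partial_t(w+z^2)+\partial_x(z^2-w)=0,\qquad \partial_t(z+w^2)+\partial_x(z-w^2)=0
\end{equation}
satisfies \eqref{eq:R} near the origin and has there the strictly convex entropy $w^2+z^2$. It has uniformly arbitrarily small weak solutions in $C^{\alpha_*}(\R^2)$ that violate the corresponding companion law.

{\rm(ii)} For every $\alpha<1/3$ there are $n$, a strictly hyperbolic system with $G_0(U)=U$, $G_1\in C^2(\R^n;\R^n)$ and entropy $Q_0=|U|^2/2$, and a weak solution $U\in C^\alpha((0,1)^2)$ for which $\diver Q(U)$ is a negative constant.
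\end{thm}

\begin{rem}
\begin{itemize}
\item A shock of Burgers' equation rules out $\alpha\le1/p$. Together with Theorem \ref{thm:sharp}(i), this makes the conditions on $(\alpha,p)$ in Theorems \ref{thm:main} and \ref{thm:gnl} necessary as well as sufficient for the respective classes of systems.
\item The case $p=3$ of Theorem \ref{thm:main} is the criterion of \cite{GMS}. For bounded functions the condition $\alpha>1/p$ becomes weaker as $p$ grows, and the theorem says that $3$ can be replaced by $3+2\sqrt2$ and by nothing larger. The endpoint space of \cite{B2} is not contained in our classes, but it requires $1/3$ of a derivative.
\item It is enough to assume the Besov regularity in $x$; see Section \ref{sec:not}.
\item We do not determine the threshold for \emph{smooth} systems without Riemann invariants, since the flux in Theorem \ref{thm:sharp}(ii) has finite smoothness. We do not claim that the solutions in (i) obey an entropy inequality.
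\end{itemize}
\end{rem}

The exponent $\alpha_*$ comes from a bootstrap. We show that if all entropy productions have regularity $s-1$, then they have regularity $s'-1$ with $s'=2\alpha/(1+\alpha-s)$. The map $s\mapsto s'$ has no fixed point exactly when $\alpha>\alpha_*$. Its value $2\alpha/(1-\alpha)$ at $s=2\alpha$ is familiar from the regularity of the Euler dissipation \cite{DDII}. To iterate, we decompose companions into half-entropies in the manner of Perthame and Tzavaras \cite{PT}. We then regularize the level sets of the Riemann invariants by total variation minimization \cite{ROF}, which avoids the cubic commutator. Theorem \ref{thm:gnl} rests on an averaged form of Lax's blow-up argument \cite{La}, taken along characteristics as in \cite{Da06}. The example in Theorem \ref{thm:sharp}(i) is a Nash iteration \cite{Na} using the mechanism of \cite{CVY}. The one in (ii) adapts Whitney's function \cite{Wh35}, viewed as in \cite{Ha03}.

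Section \ref{sec:not} collects notation and two lemmas, Section \ref{sec:proofs} contains the proofs, and Section \ref{sec:app} gives applications.

\section{Notation and auxiliary estimates}\label{sec:not}

We say that $U$ belongs locally to $B^\alpha_{p,\infty}$ if $\|U(\cdot+Z)-U\|_{L^p}\le C|Z|^\alpha$ on each compact subset of $\CX$, for small $Z$. For bounded $U$ we may decrease $\alpha$, decrease $p$, or replace $(\alpha,p)$ by $(\alpha p/q,q)$ with $q>p$. For weak solutions it suffices to test increments in $x$. Indeed, mollifying \eqref{eq:law} in $x$ at scale $h$ then bounds the time increments of $G_0(U)$ over time $h$ by $Ch^\alpha$ in $L^p$, and $G_0^{-1}$ is Lipschitz on $G_0(\CR)$.

We fix a Borel representative of $U$ with values in $\CR$. We write $\Box_\ell(X)=X+[-\ell,\ell]^2$, and $mI$ for the concentric $m$-fold dilate of an interval $I$. The uncentred maximal operators in one variable are $\CM_t$ and $\CM_x$.

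Let $\zeta\in C_c^\infty(\R;[0,1])$ be even, with $\{\zeta>0\}=(-1,1)$. Let $\rho_\ell$ be the multiple of $\zeta(t/\ell)^3\zeta(x/\ell)^3$ with integral one, and put $[f]_\ell=\rho_\ell*f$. Then
\begin{equation}\label{eq:kernel}
\rho_{\ell/2}-\rho_\ell=\diver R_\ell,\qquad R_\ell(X)=\int_{\ell/2}^\ell r^{-1}X\rho_r(X)\,dr,\qquad\|R_\ell\|_{L^1}\le C\ell .
\end{equation}

The first lemma lets us treat Besov functions as H\"older functions with a variable constant. It combines devices of Haj\l asz \cite{Ha96} and Rubio de Francia \cite{RdF}.

\begin{lem}\label{lem:weight}
Let $U$ belong locally to $B^{\alpha_0}_{p,\infty}$ with $p<\infty$. Let $\alpha<\alpha_0$ and $1<\gamma<\alpha p$, and let $\CD\Subset\CX$ be a disc. There is $\Lambda\colon\R^2\to[1,\infty]$ in $L^{\alpha p}_{loc}$ such that
\begin{gather}
|U(X)-U(Y)|\le C|X-Y|^\alpha\big(\Lambda(X)^\alpha+\Lambda(Y)^\alpha\big)\quad\text{for all }X,Y\in\CD,\label{eq:haj}\\
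\fint_S\Lambda^\gamma\le C\inf_S\Lambda^\gamma\quad\text{for all segments and rectangles $S$ parallel to the axes.}\label{eq:A1}
\end{gather}
\end{lem}

\begin{proof}
Multiply $U$ by a cutoff equal to one on $\CD$. Put
\[
H(X)=\sum_\ell\ell^{-\alpha}\fint_{|Z|<\ell}|U(X+Z)-U(X)|\,dZ,
\]
summed over dyadic $\ell\le8\operatorname{diam}\CD$. Then $H\in L^p$. Comparing $U(X)$ and $U(Y)$ with the values of $U$ on a common ball gives \eqref{eq:haj} with $H$ in place of $\Lambda^\alpha$. The operator $\CM=\CM_t+\CM_x$ has a finite norm $C_0$ on $L^{\alpha p/\gamma}$. Set
\[
\Lambda^\gamma=1+\sum_{j\ge0}(2C_0)^{-j}\CM^j(H^{\gamma/\alpha}).
\]
Then $\Lambda^\alpha\ge H$ and $\CM(\Lambda^\gamma)\le C\Lambda^\gamma$ everywhere, which gives \eqref{eq:A1}.
\end{proof}

By \eqref{eq:A1}, the infima of $\Lambda$ over nested squares of comparable size are comparable. For fixed $t$ put $\varpi(I)=\int_I\Lambda(t,x)\,dx$. H\"older's inequality and \eqref{eq:A1} give
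\begin{equation}\label{eq:small}
\varpi(I')\le C(|I'|/|I|)^{1-1/\gamma}\varpi(I)\qquad\text{for intervals }I'\subseteq5I .
\end{equation}

We turn to the companions. Choose $r_0>0$ and a closed box $\CK$ such that $\CN=\{W:\dist_\infty(W,\CR)<r_0\}$ satisfies $\CN\Subset\CO$ and $\CN\subseteq\CK$. If $n\ge3$ we take $\CK\subseteq\CO$. If $n\le2$ we extend the $\lambda_i$ from $\CN$ to smooth, strictly ordered functions on $\CK$.

From now on, a companion is a $C^2$ pair $(\eta,q)$ with $\partial_iq=\lambda_i\partial_i\eta$ for all $i$. On $\CN$ this agrees with the earlier definition, with $\CB=D\eta\,(DG_0)^{-1}$. On a box, $q$ exists if and only if
\begin{equation}\label{eq:darboux}
\partial_i\partial_j\eta=\Gamma_{ij}\partial_i\eta+\Gamma_{ji}\partial_j\eta\quad(i\ne j),\qquad\Gamma_{ij}=\frac{\partial_j\lambda_i}{\lambda_j-\lambda_i}.
\end{equation}
The integrability conditions of \eqref{eq:darboux} are void for $n\le2$. For $n\ge3$ they hold because $G_0$ is a solution with invertible differential. We use two classical consequences; see \cite[Section 7.4]{Da} and \cite[Chapter 12]{Se}.

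First, there are smooth functions $\omega_i>0$ on $\CK$ with $\partial_j\omega_i=\Gamma_{ij}\omega_i$ for $j\neq i$. Second, the Goursat problem is well posed. Given a point of $\CK$ and smooth data on the $n$ coordinate lines through it, agreeing at that point, \eqref{eq:darboux} has a smooth solution on $\CK$ with these data. It depends smoothly on the point and the data, and it is unique in $C^2$ on each sub-box containing the point. The problem is a linear Volterra system for $D\eta$, so $\CK$ need not be small.

\begin{lem}\label{lem:half}
For $V\in\CR$, $1\le i\le n$ and $|\xi-V_i|<r_0$ there are companions $E^{i,\xi}=(\eta,q)$ on $\CK$, smooth in $\xi$ and uniformly bounded in $C^2$, such that, with uniform constants,
\begin{equation}\label{eq:sign}
\eta(W)(W_i-\xi)\ge c_0|W_i-\xi|^2,\qquad|E^{i,\xi}(W)|\le C|W_i-\xi| .
\end{equation}
Every companion $Q$ on $\CN$ with $Q(V)=0$ and $DQ(V)=0$ has a representation
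\begin{equation}\label{eq:rep}
Q(W)=\sum_i\int_{V_i}^{W_i}\phi_i(\xi)E^{i,\xi}(W)\,d\xi\quad\text{for }|W-V|_\infty<r_0,\qquad|\phi_i|\le C\|Q\|_{C^2}.
\end{equation}
\end{lem}

\begin{proof}
Take as base point $V$ with its $i$-th coordinate replaced by $\xi$. Prescribe $\eta=k^{-1}\sinh(k(W_i-\xi))$ on the $i$-th coordinate line and $\eta=0$ on the others. By uniqueness in the remaining variables, $\eta=0$ on $\{W_i=\xi\}$. So $q$ is constant there, and we take this constant to be zero.

Let $M(r)$ be the maximum of $|\partial_j\eta|$, $j\neq i$, over the slice $\{W_i=r\}$, and let $H(r)=\cosh(k(r-\xi))$. Integrating \eqref{eq:darboux} within a slice gives
\[
\partial_i\eta(W)=\frac{\omega_i(W)}{\omega_i(W')}H(W_i)+O(M(W_i)),
\]
where $W'$ is the point of the slice on the $i$-th line. Integrating \eqref{eq:darboux} in $W_i$ then gives $M(r)\le C|\int_\xi^r(M+H)|$, so $M\le CH/k$ by Gronwall's lemma. The constants do not depend on $k$. Fixing $k$ large, we obtain $\partial_i\eta\ge c_0$, and \eqref{eq:sign} follows.

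Let $f_i$ be the restriction of $Q_0$ to the $i$-th line through $V$, and put $\phi_i=f_i''-k^2f_i$. Since $E^{i,\xi}$ vanishes on $\{W_i=\xi\}$, the right side of \eqref{eq:rep} is a $C^2$ companion. It vanishes at $V$, and its first component equals $f_i$ on the $i$-th line. By uniqueness it equals $Q$.
\end{proof}

\section{The proof of the main results}\label{sec:proofs}

\subsection{Estimates of the entropy production}
Under the assumptions of Theorem \ref{thm:main} we may take $p=1/\alpha_*$. We apply Lemma \ref{lem:weight} on an arbitrary disc $\CD\Subset\CX$, with some $\alpha\in(\alpha_*,1/4)$. Define
\[
m_\ell(X)=\sup\big\{|\diver[Q(U)]_\ell(X)|:\ Q\text{ a companion on }\CN,\ \|Q\|_{C^2}\le1\big\}.
\]
We say that $(P_s)$ holds if, uniformly on compact subsets of $\CD$ and for small $\ell$,
\[
\ell\,m_\ell(X)\le C\Big(\ell\inf_{\Box_\ell(X)}\Lambda\Big)^s .
\]
Since $\ell m_\ell\le C$, property $(P_s)$ implies $(P_\tau)$ for $0<\tau<s$.

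For any $V\in\CR$, the companion
\begin{equation}\label{eq:rel}
Q-Q(V)-\CB(V)(G-G(V))
\end{equation}
has the same production as $Q$ and vanishes to second order at $V$. Taking $V=U(Y)$ with $Y\in\Box_\ell(X)$ and using \eqref{eq:haj} and \eqref{eq:A1}, we obtain $(P_{2\alpha})$. The following proposition improves on this.

\begin{prop}\label{prop:step}
Assume $(P_s)$ with $2\alpha\le s<1$. Let $X_0$ range over a compact subset of $\CD$, let $h$ be small, and put $\Lambda_0=\inf_{\Box_{10h}(X_0)}\Lambda$. If $0<A\le h\Lambda_0\le1$, then
\[
h\,m_h(X_0)\le C(A^{2\alpha}+B),\qquad
B=\begin{cases}h\Lambda_0A^{\alpha+s-1}&\text{if }\alpha+s<1,\\ (h\Lambda_0)^{\alpha+s}&\text{if }1<\alpha+s\le\gamma.\end{cases}
\]
\end{prop}

\begin{proof}
In both cases $(h\Lambda_0)^\gamma\le(h\Lambda_0)^{\alpha+s}\le B$. Let $X_0=0$, $J=(-h,h)$, and
\[
\zeta_h=\zeta(\cdot/h),\qquad\varphi=\zeta_h^3,\qquad\psi(t,x)=\varphi(t)\varphi(x),\qquad c=A^{1+\alpha}/\Lambda_0 .
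\]
Note that $c\le h(h\Lambda_0)^\alpha$.

\emph{Step 1: reduction to level sets.} We must bound $\int Q(U)\cdot\nabla\psi$ by $Ch(A^{2\alpha}+B)$. Choose $X_1\in\Box_{10h}(0)$ with $\Lambda(X_1)\le2\Lambda_0$, and let $V=U(X_1)$. Then
\begin{equation}\label{eq:V}
|U-V|\le C(h\Lambda)^\alpha\quad\text{on }\Box_{10h}(0).
\end{equation}
Replace $Q$ by \eqref{eq:rel} and use \eqref{eq:rep}, with $\phi_i=0$ for $|\xi-V_i|\ge r_0$. The set where $|U-V|_\infty\ge r_0$ has measure at most $Ch^2(h\Lambda_0)^\gamma$, so it contributes at most $ChB$.

Fix $i$ and write $w=U_i$, $E=(\eta,q)=E^{i,\xi}(U)$, $\chi=1_{\{w>\xi\}}$ and $\bar\chi=1_{\{V_i>\xi\}}$. All integrals in $\xi$ are over $|\xi-V_i|<r_0$. It suffices to prove
\begin{equation}\label{eq:goal}
\int\Big|\int(\chi-\bar\chi)E\cdot\nabla\psi\,dX\Big|\,d\xi\le Ch(A^{2\alpha}+B).
\end{equation}

\emph{Step 2: splitting the production.} Let $\ell$ run over the numbers $2^{-j}h$, $j\ge0$, that exceed a dyadic fraction $\delta\le c$ of $h$. At the end we let $\delta\to0$. Put $\mu_\ell=\diver[E]_\ell$ and split
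\[
\mu_{\ell/2}+\mu_\ell=\nu'_\ell+\nu''_\ell,
\]
where $\nu'_\ell$ is the restriction to $\{(\ell\Lambda)^\alpha\le c/\ell\}$. Define the smooth fields
\[
e=\sum_\ell R_\ell*\nu'_\ell,\qquad(v,F)=\rho_\delta*\rho_\delta*E-e .
\]
By \eqref{eq:kernel} and telescoping,
\begin{equation}\label{eq:source}
v_t+F_x=\sigma:=\rho_h*\mu_h+\sum_\ell(\rho_{\ell/2}-\rho_\ell)*\nu''_\ell .
\end{equation}

Let $\mathfrak e=\sup_\xi|e|$. Below, $t\in J$ is such that $\Lambda(t,\cdot)$ is locally integrable, and $I$ is an interval meeting $J$ with $|I|\le2h$. For $\tau\in\{\alpha,s\}$, property $(P_\tau)$ gives
\[
|R_\ell*\nu'_\ell(t,x)|\le C\min\big\{\varpi((x-\ell,x+\ell))^\tau,\ (c/\ell)^{\tau/\alpha}\big\}.
\]
Use the first bound and \eqref{eq:small} for $\ell\le|I|$, and the second for $\ell>|I|$. Summing, we get
\begin{equation}\label{eq:e}
\sup_{3I}\mathfrak e\le C\big(\varpi(I)^\tau+(c/|I|)^{\tau/\alpha}\big),\qquad\tau\in\{\alpha,s\}.
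\end{equation}
By \eqref{eq:haj} and \eqref{eq:A1},
\begin{equation}\label{eq:b}
|(v,F)-E|\le Cb,\qquad b:=\mathfrak e+\min\{1,(\delta\Lambda)^\alpha\}.
\end{equation}
Also $|q|\le C|\eta|$ by \eqref{eq:sign}. Compare $\rho_\delta*\rho_\delta*E(t,x)$ with $E(t,x')$, where $x'$ nearly minimizes $\Lambda(t,\cdot)$ on $(x-\delta,x+\delta)$. This gives, for every $x\in J$,
\begin{equation}\label{eq:F}
|F|\le C\big(|v|+\mathfrak e+o_\delta(t)\big),\qquad o_\delta(t):=\min\Big\{1,\sup_{x\in J}\varpi((x-\delta,x+\delta))^\alpha\Big\}.
\end{equation}
For a.e.\ $t$ we have $o_\delta(t)\to0$ as $\delta\to0$.

\emph{Step 3: a regularized level set.} For each $(t,\xi)$ let $g\in BV_{loc}(J;[0,1])$ maximize
\[
\int_J\varphi\,v(t,x)\,g\,dx-c\int_J\varphi\,|Dg| ,
\]
and call the maximum $\mathcal F(t)$. Maximizers exist by compactness and lower semicontinuity of the variation. They lie in a fixed compact subset of $L^1(J)$ and form a closed graph over $(t,\xi)$, so we can choose $g$ measurably.

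Composing $g$ with diffeomorphisms of $J$ close to the identity gives $\varphi v\,Dg+c\varphi'|Dg|=0$. Hence
\begin{equation}\label{eq:EL}
\varphi|v|=c|\varphi'|\qquad|Dg|\text{-a.e.}
\end{equation}
The function $\mathcal F$ is Lipschitz. Where it is differentiable, $\mathcal F'(t)=\int\varphi v_tg\,dx$, as one sees by using $g(t)$ as a competitor at nearby times. Insert this and \eqref{eq:source} into $\int(\varphi\mathcal F)'dt=0$, and integrate by parts in $x$. We may subtract the constant $\bar\chi$ from $g$, again by \eqref{eq:source}. The result is
\begin{equation}\label{eq:id}
\int(g-\bar\chi)\big((v,F)\cdot\nabla\psi+\sigma\psi\big)\,dX
=c\iint\psi_t\,|Dg|\,dt-\iint\psi F\,Dg\,dt .
\end{equation}

\emph{Step 4: a local estimate for $g$.} At fixed $t$ define, on $J$,
\[
d=\int|g-\chi|\,d\xi,\qquad\Delta=\int|g-\chi|\,|w-\xi|\,d\xi,\qquad\pi=\int|Dg|\,d\xi ,
\]
and extend them by zero. Since $|g-\chi|\le1$, we have $d^2\le4\Delta$. We claim that
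\begin{equation}\label{eq:cacc}
\int_I\zeta_h^2\,(\Delta\,dx+c\,d\pi)\le C|I|\big(\varpi(I)^\alpha+c/|I|\big)^2 .
\end{equation}

Let $\bar w$ be the mean of $w$ over $3I$, and let $g_0=1_{\{\bar w>\xi\}}$. For a Lipschitz function $0\le\theta\le1$, the competitor $g+\theta(g_0-g)$ gives
\[
\int\varphi\theta\,v\,(g_0-g)\,dx+c\int\varphi\theta\,|Dg|\le c\int\varphi|\theta'|\,|g-g_0|\,dx .
\]
By homogeneity this holds for every Lipschitz $\theta\ge0$. By \eqref{eq:sign} and \eqref{eq:b},
\[
v(g_0-g)\ge c_0|w-\xi||g-\chi|-C|w-\xi||g_0-\chi|-Cb|g-g_0| .
\]
Integrate in $\xi$, noting that $\int|g-g_0|\,d\xi\le d+|w-\bar w|$. Young's inequality and $d^2\le4\Delta$ yield
\[
\int\varphi\theta\,(\Delta\,dx+c\,d\pi)\le C\int\varphi\Big(\theta|w-\bar w|^2+\theta b^2+c^2\frac{|\theta'|^2}{\theta}\Big)dx .
\]
Take $\theta=\vartheta^2/(\zeta_h+\epsilon)$, where $\vartheta$ is a standard cutoff between $I$ and $3I$. Then $\varphi\theta\le1$ and $\varphi|\theta'|^2/\theta\le C|I|^{-2}$, and on $I$ we have $\varphi\theta\to\zeta_h^2$ as $\epsilon\to0$.

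By \eqref{eq:haj} and \eqref{eq:small}, $\fint_{3I}|w-\bar w|^2\le C\varpi(I)^{2\alpha}$. Moreover $\fint_{3I}b^2\le C(\varpi(I)^\alpha+c/|I|)^2$. For the part $\mathfrak e$ of $b$ this is \eqref{eq:e}. For the other part it follows from Jensen's inequality if $|I|\ge\delta$, and from $c/|I|\ge1$ otherwise. This proves \eqref{eq:cacc}.

\emph{Step 5: the error terms.} Write
\[
(\chi-\bar\chi)E=(\chi-g)E+(g-\bar\chi)\big(E-(v,F)\big)+(g-\bar\chi)(v,F).
\]
By \eqref{eq:sign} and \eqref{eq:b}--\eqref{eq:id}, the left side of \eqref{eq:goal} is at most $C(T_1+T_2+T_3+T_4)$, where
\begin{align*}
T_1&=\iint|\nabla\psi|\big((\Delta+\mathfrak e)\,dx+c\,d\pi\big)dt,&
T_2&=\iint\psi\,\mathfrak e\,d\pi\,dt,\\
T_3&=\int\Big|\int\sigma\psi(g-\bar\chi)\,dX\Big|d\xi,&
T_4&=\int|\nabla\psi|(\delta\Lambda)^\alpha dX+\iint\psi\,o_\delta\,d\pi\,dt .
\end{align*}

At each time, cover $J$ by consecutive intervals $I$ with $|I|\varpi(I)^\alpha=c$. Since $\varpi(I)\ge\Lambda_0|I|$, these satisfy $|I|\le h$ and $\varpi(I)\ge A$. Put $\Sigma_\beta=\int_J\sum_I\varpi(I)^\beta dt$. For $\beta\le1$ we have $\varpi(I)^\beta\le A^{\beta-1}\varpi(I)$, while for $\beta>1$ we have $\sum\varpi(I)^\beta\le(\sum\varpi(I))^\beta$. Hence, by \eqref{eq:A1},
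\[
\Sigma_\beta\le Ch^2\Lambda_0A^{\beta-1}\quad(\beta\le1),\qquad\Sigma_\beta\le Ch(h\Lambda_0)^\beta\quad(1<\beta\le\gamma).
\]
On these intervals, \eqref{eq:e} and \eqref{eq:cacc} read
\[
\sup_I\mathfrak e\le C\varpi(I)^s,\qquad\int_I\zeta_h^2(\Delta\,dx+c\,d\pi)\le Cc\,\varpi(I)^\alpha .
\]
Since $|\nabla\psi|\le Ch^{-1}\zeta_h(x)^2$, $s\ge2\alpha$ and $A\le1$, we obtain
\[
T_1\le Ch^{-1}c\,(\Sigma_\alpha+\Sigma_{s-\alpha})\le Ch(A^{2\alpha}+A^s)\le ChA^{2\alpha},\qquad T_2\le C\Sigma_{\alpha+s}\le ChB .
\]
The bound $\int\psi\,d\pi\le C\sum_I\varpi(I)^\alpha$ is integrable in $t$ and independent of $\delta$. So $T_4\to0$ by dominated convergence.

For $T_3$, put $f=\psi(g-\bar\chi)$ and move the convolutions in \eqref{eq:source} onto $f$. Applying \eqref{eq:cacc} on horizontal slices gives
\[
\fint_{\Box_\ell(Y)}\psi d\le C\big((\ell\Lambda(Y))^\alpha+c/\ell\big).
\]
With \eqref{eq:V} and $(P_s)$, this bounds the contribution of $\rho_h*\mu_h$ by $Ch(h\Lambda_0)^{\alpha+s}\le ChB$.

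The kernel $\rho_{\ell/2}-\rho_\ell$ has mean zero, and $\int|\chi(Z)-\chi(Y)|\,d\xi\le|w(Z)-w(Y)|$. Therefore
\begin{align*}
\int|(\rho_{\ell/2}-\rho_\ell)*f(Y)|\,d\xi
&\le C\fint_{\Box_\ell(Y)}\big(\psi d+|w-w(Y)|\big)+C\frac\ell h|w(Y)-V_i|\\
&\le C\big((\ell\Lambda(Y))^\alpha+c/\ell\big).
\end{align*}
Where $\nu''_\ell\ne0$ we have $c/\ell<(\ell\Lambda)^\alpha$, and so also $\ell\Lambda>A$. Using $(P_s)$ once more, the remaining part of $T_3$ is at most
\[
C\int_{\Box_{2h}(0)}\Lambda\sum_{\ell\le h,\ \ell\Lambda>A}(\ell\Lambda)^{\alpha+s-1}\,dY\le ChB .
\]
Here the geometric sum is at most $CA^{\alpha+s-1}$ in the first case and $C(h\Lambda)^{\alpha+s-1}$ in the second, and we have used \eqref{eq:A1}. Letting $\delta\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $(P_s)$ holds with $2\alpha\le s<1-\alpha$. If $h\Lambda_0\le1$, apply Proposition \ref{prop:step} with $A=(h\Lambda_0)^{1/(1+\alpha-s)}\le h\Lambda_0$. Otherwise use $hm_h\le C$. We obtain $(P_{s'})$, where
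\[
s'=\frac{2\alpha}{1+\alpha-s},\qquad s'-s=\frac{s^2-(1+\alpha)s+2\alpha}{1+\alpha-s}.
\]
The discriminant $\alpha^2-6\alpha+1$ of the numerator is negative, because $\alpha>\alpha_*$. Thus $s'-s$ is bounded below by a positive constant. Starting from $(P_{2\alpha})$, we conclude that $(P_s)$ holds for some $s>1-\alpha$. Decreasing $s$, we may assume that $s<1$ and $1<\alpha+s\le\gamma$.

The second case of the proposition, with $A\to0$, now gives $m_h\le Ch^{\alpha+s-1}\Lambda^{\alpha+s}$. This tends to zero in $L^1_{loc}(\CD)$, so $\diver Q(U)=0$ in $\CD$. \qed

\subsection{Oscillation estimates under genuine nonlinearity}
For a square $\Box$, let $\osc_h(t;\Box)$ be the essential supremum of $|U(t,x)-U(t,x')|$ over $(t,x),(t,x')\in\Box$ with $|x-x'|\le h$. It is zero if there are no such points. The operator $\CM_2f=(\CM_t(f^2))^{1/2}$ is sublinear and bounded on $L^3(\R)$.

\begin{lem}\label{lem:osc}
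Let the system be genuinely nonlinear. There are $C_1\ge\max\{1,\operatorname{diam}\CR\}$ and $L$, depending only on $G$ and $\CR$, with the following property. Let $K=2^N$ with $N\ge1$, let $0<h\le T$, and suppose that $\Box_{R+LT}(X)\subset\CX$. Put $a=\osc_{h/K}(\cdot\,;\Box_{R+LT}(X))$. Then, for a.e.\ $t$,
\[
\osc_h(t;\Box_R(X))\le C_1N\big(h/T+f(t)\big),\qquad f:=\CM_2(a+K^2a^{3/2}).
\]
\end{lem}

\begin{proof}
Let $\eps=h/K$, and let $u_\eps$ be the mollification of $G_0(U)$ in $x$ at scale $\eps$. Put $W=\Pi(u_\eps)$, where $\Pi\colon\R^n\to\CK$ is smooth and equals $G_0^{-1}$ near $G_0(\CR)$. By \eqref{eq:law}, $W$ is Lipschitz and
\[
|W-U|+\eps|D_XW|\le Ca(t).
\]
Suppose $a(t)$ is below a fixed small constant $a_*$. By Taylor's formula, the commutator between the mollification and $G_1\circ G_0^{-1}$ is $O(a^2)$, and its $x$-derivative is $O(a^2/\eps)$. Multiplying the mollified system by $D\Pi(u_\eps)$ gives
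\begin{equation}\label{eq:W}
\partial_tW_j+\lambda_j(W)\partial_xW_j=\partial_xr_j+O(a^3/\eps),\qquad|r_j|+\eps|\partial_xr_j|\le Ca^2 .
\end{equation}

Fix $i$, and write $w=W_i$ and $\lambda=\lambda_i(W)$. Changing the sign of $U_i$ if needed, assume $\partial_i\lambda_i>0$. Let $P_\ell$ be convolution in $x$ with the probability density $\frac3{2\ell}(1-|x|/\ell)_+^2$. With $k(y)=\operatorname{sgn}(y)(1-|y|)_+$ we have
\[
\ell\,\partial_xP_\ell w(t_0,x_0)=\frac3\ell\int k\Big(\frac{x-x_0}\ell\Big)w(t_0,x)\,dx .
\]
We claim that, for $\eps\le\ell\le h$, a.e.\ $t_0$, and $(t_0,x_0)\in\Box_{R+4h}(X)$,
\begin{equation}\label{eq:wave}
\ell\,|\partial_xP_\ell w(t_0,x_0)|\le C\big(h/T+f(t_0)\big).
\end{equation}

Let $\bar x(t)$, $|t-t_0|\le T$, be the integral curve of $\lambda$ through $(t_0,x_0)$. For large $L$, all points used below lie in $\Box_{R+LT}(X)$. Define
\[
\omega=\frac{\omega_i(W)}{\omega_i(W(t_0,x_0))},\qquad y(t,x)=\int_{\bar x(t)}^x\omega\,dx',\qquad\tilde w=w-w(t,\bar x(t)).
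\]
On $\{|y|\le\ell\}$ the oscillation of $W(t,\cdot)$ is at most $CKa$. When $a(t)\le a_*$, equation \eqref{eq:W} and the relation $\partial_j\omega_i=\Gamma_{ij}\omega_i$ give
\[
\omega_t+(\lambda\omega)_x=\omega\,\partial_i\lambda_i(W)\,w_x+O(a^2/\eps).
\]
Integrating from $\bar x(t)$, we find on $\{|y|\le\ell\}$ that
\[
y_t+\lambda y_x=\kappa(t)\tilde w+O(K^2a^2),\qquad\kappa(t):=(\omega\,\partial_i\lambda_i)(t,\bar x(t))\ge1/C .
\]

Consider $M(t)=\int k(y/\ell)\,w\,dy=\int k(y/\ell)\,\tilde w\,dy$. It is Lipschitz, and
\begin{align*}
M'&=\int k(y/\ell)\big(\omega(w_t+\lambda w_x)-(y_t+\lambda y_x)w_x\big)\,dx\\
&=-\frac{\kappa}{2\ell}\int_{-\ell}^\ell\tilde w^2\,dy+O(a^2+K^3a^3).
\end{align*}
Here we integrated by parts in the terms $\partial_xr_i$ and $\tilde ww_x$. The jump of $k$ does not contribute to the latter, because $\tilde w=0$ at $y=0$. The Cauchy--Schwarz inequality gives
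\begin{equation}\label{eq:ric}
M'\le-c_1M^2/\ell^2+C(a^2+K^3a^3).
\end{equation}
This also holds when $a(t)>a_*$, since always $|M'|\le CK^2$ and $|M|\le C\ell$.

Let $T'\le T$, and let $S$ be the integral of the last term of \eqref{eq:ric} over $|t-t_0|\le T'$. If $M(t_0)<-S-\ell^2/(c_1T')$, comparison with the Riccati equation forces $M$ to blow up before $t_0+T'$. If $M(t_0)>S+\ell^2/(c_1T')$, the same happens backward in time. Hence
\[
|M(t_0)|\le C\ell^2/T'+CT'f(t_0)^2 .
\]
Choosing $T'=\min\{T,\ell/f(t_0)\}$ gives $|M(t_0)|\le C\ell(h/T+f(t_0))$. At time $t_0$ we have $y_x=1+O(Ka)$, so
\[
\ell\,\partial_xP_\ell w(t_0,x_0)=3M(t_0)/\ell+O(K^2a(t_0)^2).
\]
Since $a+K^2a^2\le Cf$ a.e., \eqref{eq:wave} follows.

Finally, write
\[
P_\ell-P_{\ell/2}=(1-P_{\ell/2})P_\ell-(1-P_\ell)P_{\ell/2}.
\]
By \eqref{eq:wave}, each of the $N$ dyadic differences between $P_\eps w$ and $P_hw$ is at most $C(h/T+f)$. So is the oscillation of $P_hw$ over distance $h$. As $|U_i-P_\eps w|\le Ca$, the lemma follows.
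\end{proof}

\subsection{Proof of Theorem \ref{thm:gnl}}
We may assume that $3\le p<\infty$ and that Lemma \ref{lem:weight} applies with $\beta:=\alpha p-1\in(0,1]$. Let $h\le T/2$, and suppose that $\Box^*=\Box_{(1+2L)T}(X)$ lies in $\CD$. Put
\[
h_m=K^{-m}h,\qquad R_0=T,\qquad R_{m+1}=R_m+2^{-m}LT,\qquad a_m=\osc_{h_m}(\cdot\,;\Box_{R_m}(X)).
\]
Morrey's argument on horizontal lines, applied to \eqref{eq:haj}, gives
\begin{equation}\label{eq:morrey}
\|a_m\|_{L^p}^p\le Ch_m^\beta\,\Xi,\qquad\Xi:=\int_{\Box^*}\Lambda^{\alpha p}\,dX .
\end{equation}

For bounded $a\ge0$ we have $K^2a^{3/2}\le a+C_Na^{p/3}$, and the last term is not needed if $a\le K^{-4}$. Lemma \ref{lem:osc}, with $2^{-m}T$ in place of $T$, therefore gives
\[
a_m\le\Gamma\big((2/K)^mh/T+\CM_2a_{m+1}\big)+C_N\CM_2(a_{m+1}^{p/3}),\qquad\Gamma:=2C_1N .
\]
Put $A_m=(2\Gamma)^{1-m}h/T$. If $K\ge4\Gamma$, then $\Gamma((2/K)^mh/T+A_{m+1})\le A_m$. Hence
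\begin{equation}\label{eq:iter}
\|(a_m-A_m)_+\|_{L^3}\le C_2\Gamma\|(a_{m+1}-A_{m+1})_+\|_{L^3}+C_N\|a_{m+1}\|_{L^p}^{p/3},
\end{equation}
where $C_2$ is an absolute constant. Since $\Gamma$ is only logarithmic in $K$, we can fix $N$ with $K\ge4\Gamma$ and $C_2\Gamma K^{-\beta/p}\le1/2$. Then $(C_2\Gamma)^m\|a_m\|_{L^3}\to0$ by \eqref{eq:morrey}. Iterating \eqref{eq:iter}, we obtain
\[
\|(a_0-A_0)_+\|_{L^3}^3\le Ch^\beta\,\Xi,\qquad A_0=2\Gamma h/T .
\]

Thus the part of $\Box_{T/2}(X)$ where $|U(t,x+h)-U(t,x)|>2A_0$ has measure at most $CTh^\beta A_0^{-3}\Xi$. Cover a compact subset $\CD'$ of $\CD$ by such squares, with bounded overlap of the $\Box^*$, and choose $T$ so that $2A_0=A$. For $Ch\le A\le\operatorname{diam}\CR$ this gives
\[
\big|\{(t,x)\in\CD':|U(t,x+h)-U(t,x)|>A\}\big|\le Ch^{1+\beta}A^{-4}.
\]
Integrating against $A^4\,dA$ yields $\|U(\cdot,\cdot+h)-U\|_{L^5(\CD')}^5\le Ch^{1+\beta}$. So $U$ belongs locally to $B^{(1+\beta)/5}_{5,\infty}$. As $(1+\beta)/5>1/5>\alpha_*$, Theorem \ref{thm:main} applies.

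If $U$ is continuous and $h$ is small, then $a_m\le K^{-4}$ for all $m$. The last term of \eqref{eq:iter} is then absent, and we get $a_0\le2\Gamma h/T$. Taking $T$ comparable to $\dist(X,\partial\CX)$ gives the stated bound for $\partial_xU$. The bound for $\partial_tU$ follows from \eqref{eq:law}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
(i) Put $y_\pm=(t\pm x)/2$ and $\partial_\pm=\partial_t\pm\partial_x$. System \eqref{eq:model} reads
\[
\partial_-w+\partial_+(z^2)=0,\qquad\partial_+z+\partial_-(w^2)=0 .
\]
It satisfies \eqref{eq:R} near the origin with speeds $\mp1$, and $Q=(w^2+z^2,z^2-w^2)$ is a companion. Since $DG_0(0)$ is the identity and $DQ_0(0)=0$, the entropy $Q_0$ is strictly convex in the conserved variables near the origin.

We look for $w=\partial_+\phi$ and $z=\partial_-\psi$ such that the defects
\[
D_-=-\partial_-\phi-z^2,\qquad D_+=-\partial_+\psi-w^2
\]
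vanish. Then $(w,z)$ is a weak solution, and $\diver Q=-\partial_+\partial_-(\phi+\psi)$.

Let $\beta=1+1/\sqrt2$, so that $\beta(2\beta-1)/(\beta-1)=1/\alpha_*$. For a large $M$, a small $\eps$ and any $\mu_0\ge1$, set
\[
d_q=M2^q\eps^{\beta^q},\qquad\mu_{q+1}=M\mu_qd_q/d_{q+1}^2 .
\]
If $\eps$ is small in terms of $M$, then $d_{q+1}\le d_q/2$, $\mu_{q+1}\ge4\mu_q$, and $\sum d_q$ is as small as we wish. We construct smooth $\phi_q,\psi_q$ on $\R^2$ whose associated quantities satisfy
\begin{equation}\label{eq:ind}
|D_\pm-d_q^2|\le d_q^2/4,\quad|\nabla D_\pm|\le d_q^2\mu_q,\quad|w|+|z|\le1,\quad|\nabla w|+|\nabla z|\le\mu_q .
\end{equation}
Start with $\phi_0=-d_0^2y_-+\chi$ and $\psi_0=-d_0^2y_+$, where $\chi\in C_c^\infty(\R^2)$ is nonzero and very small in $C^2$.

Given stage $q$, write $\mu=\mu_{q+1}$, and let $\langle\cdot\rangle$ denote mollification at scale $1/\mu$. Put $a=(2D_--2d_{q+1}^2)^{1/2}$ and $b=(2D_+-2d_{q+1}^2)^{1/2}$, and define
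\begin{align*}
\phi_{q+1}&=\phi_q+\mu^{-1}\big(\langle b\rangle\sin\mu y_+-2\langle za\rangle\sin\mu y_--\tfrac14\langle a^2\rangle\sin2\mu y_-\big),\\
\psi_{q+1}&=\psi_q+\mu^{-1}\big(\langle a\rangle\sin\mu y_--2\langle wb\rangle\sin\mu y_+-\tfrac14\langle b^2\rangle\sin2\mu y_+\big).
\end{align*}
By \eqref{eq:ind}, $d_q\le a,b\le2d_q$. Each of the six coefficients $f$ satisfies $|f|\le Cd_q$ and $|\nabla f|\le Cd_q\mu_q$, with absolute constants.

Let $\mathcal E$ denote any function with $\mu|\mathcal E|+|\nabla\mathcal E|\le Cd_q\mu_q$. The functions $f-\langle f\rangle$ and $\mu^{-1}\nabla\langle f\rangle$ are of this type. So is the product of an $\mathcal E$ with a bounded function whose gradient is $O(\mu)$. Hence
\begin{gather*}
w_{q+1}=w+b\cos\mu y_++\mathcal E,\qquad z_{q+1}=z+a\cos\mu y_-+\mathcal E,\\
\partial_-\phi_{q+1}=\partial_-\phi_q-2za\cos\mu y_--\tfrac12a^2\cos2\mu y_-+\mathcal E .
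\end{gather*}
The new defect $D_-$ therefore equals $D_--a^2/2+\mathcal E=d_{q+1}^2+\mathcal E$, and likewise for $D_+$. Since $d_q\mu_q=d_{q+1}^2\mu/M$, the first two bounds in \eqref{eq:ind} hold at stage $q+1$ once $M$ is a large absolute constant. The increments of $(w,z)$ are $O(d_q)$, with gradients $O(d_q\mu_{q+1})$. This gives the other two bounds for small $\eps$.

Now $\mu_{q+1}/\mu_q=2^{-q-2}\eps^{-(2\beta-1)\beta^q}$, so $\mu_{q+1}\le\mu_02^{-q^2/2}\eps^{-\beta^q/\alpha_*}$. The increments of $(w,z)$ thus have $C^{\alpha_*}$ norm at most
\[
Cd_q\mu_{q+1}^{\alpha_*}\le CM\mu_0^{\alpha_*}2^{q-\alpha_*q^2/2},
\]
which is summable. The potentials converge in $C^1$ and the defects tend to zero. The limit is a uniformly small weak solution in $C^{\alpha_*}(\R^2)$.

Finally, $|\phi-\phi_0|+|\psi-\psi_0|\le C/\mu_0$, while $\partial_+\partial_-(\phi_0+\psi_0)=\partial_+\partial_-\chi\ne0$. So $\diver Q\ne0$ if $\mu_0$ is large.

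\smallskip
(ii) Fix $\alpha<H<\beta<1/3$ and $n$ with $(n-1)(\beta-H)>4/\alpha$. Let $B_1,\dots,B_n$ be independent fractional Brownian motions of Hurst index $H$, and put $U_i(t,x)=B_i(x-it)$ on $[0,1]^2$. Almost surely $U\in C^\alpha$.

If $|X-Y|\ge2^{-j-1}$, then all but at most one of the linear forms $x-it$ differ at $X$ and $Y$ by at least $2^{-j}/C$. The probability that $|U(X)-U(Y)|\le2^{-j\beta}$ is then at most $C2^{-j(\beta-H)(n-1)}$. A grid of mesh $2^{-j/\alpha}$ has $O(2^{4j/\alpha})$ pairs of points, and passing to the nearest grid point changes $U$ by $O(2^{-j})$. By the Borel--Cantelli lemma there is a realization with
\[
|X-Y|\le C|U(X)-U(Y)|^{1/\beta}\qquad\text{for all }X,Y\in[0,1]^2 .
\]

On the compact set $U([0,1]^2)$ define $r(U(t,x))=x$. Its increments are $O(|V-V'|^{1/\beta})$, and $1/\beta>3$. By Whitney's extension theorem \cite{Wh34}, $r$ extends to a function in $C_c^3(\R^n)$ whose derivatives of orders one to three vanish on that set. With $S=\operatorname{diag}(1,\dots,n)$ and a small $\tau>0$, put
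\[
G_1(V)=SV+\tau\nabla r(V),\qquad Q(V)=\big(\tfrac12|V|^2,\ \tfrac12V\cdot SV+\tau(V\cdot\nabla r-r)\big).
\]
The system is strictly hyperbolic, and $Q$ is a companion with $\CB(V)=V^T$. Since $\nabla r(U)=0$, the function $U$ is a weak solution, and $\diver Q(U)=-\tau\,\partial_xr(U)=-\tau$. \qed

\section{Applications}\label{sec:app}

\subsection{Compressible Euler system}
Consider
\[
\partial_t\varrho+\partial_x(\varrho v)=0,\qquad\partial_t(\varrho v)+\partial_x(\varrho v^2+P(\varrho))=0,
\]
with a smooth pressure law and $P'>0$. The functions $v\pm\int\sqrt{P'(\varrho)}\,d\varrho/\varrho$ are global Riemann invariants. Let $(\varrho,v)$ be a bounded weak solution with $\varrho$ bounded away from zero. It satisfies the local energy equality if it lies in $B^\alpha_{p,\infty}$ with $\alpha>\max\{1/p,\alpha_*\}$.

If $\varrho P''+2P'>0$, as for every polytropic gas, then $\alpha>1/p$ suffices, and H\"older solutions are locally Lipschitz. In three dimensions the H\"older threshold for the same equations is $1/3$ \cite{MQ}.

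\subsection{Nonlinear elasticity}
For the $p$-system
\[
\partial_tF=\partial_xv,\qquad\partial_tv=\partial_x\mathcal W'(F),
\]
with $\mathcal W$ smooth and $\mathcal W''>0$, the Riemann invariants are $v\pm\int\sqrt{\mathcal W''(F)}\,dF$. Theorem \ref{thm:main} gives local conservation of the energy $v^2/2+\mathcal W(F)$ for solutions with compact range, however many inflection points the stress has. If $\mathcal W'''$ does not vanish, Theorem \ref{thm:gnl} applies.

\subsection{Periodic solutions}
Let $U$ be a locally H\"older weak solution of a genuinely nonlinear system on $(0,\infty)\times\R$, periodic in $x$ and satisfying \eqref{eq:K}. By Theorem \ref{thm:gnl}, $|\partial_xU|\le C/t$. Each $U_i$ is then constant along its characteristics, so its oscillation over a period does not depend on $t$. This oscillation tends to zero as $t\to\infty$, and hence $U$ is constant.

The non-uniqueness of global periodic solutions found in \cite{CVY} therefore cannot occur in $C^\alpha$ for any $\alpha>0$. This answers, for such solutions, the question on intermediate regularity raised in \cite{CFK}. Conversely, the examples of \cite{CVY} show that continuity alone does not imply the Lipschitz bound of Theorem \ref{thm:gnl}.

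\end{document}
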